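\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
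\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Barc}{Bar}
\DeclareMathOperator*{\colim}{colim}

\title{Spherical polynomial algebras and the multiplication on $T(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, at every prime, Ravenel's filtration of $\BP$ by the spectra $T(n)$ is a filtration by framed $\mb E_2$-rings. This refines the associative structures of Beardsley and Lawson, proves Devalapurkar's conjecture that $T(n)$ is an $\mb E_2$-ring, and cannot be improved to $\mb E_3$.

The proof uses the Segal conjecture to deform the $\mb E_\infty$-structure on a polynomial algebra over the sphere. We obtain $T(n)$ by localizing the $\mb E_2$ Koszul dual of this deformation.
\end{abstract}

\tableofcontents

\section{Introduction}

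One way to put a multiplication on a spectrum is to find it inside a ring spectrum that is already understood. For associative rings this can sometimes be done by dimension alone. If the homology of a ring is polynomial on even classes $t_1,t_2,\dots$, its associative cells are indexed by the exterior algebra $\Lambda[\sigma t_1,\sigma t_2,\dots]$. When the degrees of the $t_i$ grow quickly, all of the cells involving only $t_1,\dots,t_n$ occur before the first cell involving $t_{n+1}$, and so they form a skeleton.

For $\mb E_2$-rings the cells are indexed instead by a divided power algebra $\Gamma[\sigma^2t_1,\sigma^2t_2,\dots]$. Even one polynomial generator now requires infinitely many cells, and no skeleton separates it from the others. An attempt to attach only the desired cells meets infinitely many obstructions, in homotopy groups that are largely unknown.

In this paper we move the problem across Koszul duality and ask for more structure there. After a change of grading, the $\mb E_2$ Koszul dual of a ring with polynomial homology looks like a polynomial algebra $\mb S[x_0,\dots,x_n]$ on generators of degree zero. Such an algebra can be $\mb E_\infty$. Its $\mb E_\infty$-cells are the layers of the symmetric power filtration of the sphere, and the obstructions to deforming it lie in the second stable cohomotopy groups of these layers. The Segal conjecture implies that these groups vanish.

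\subsection{Main applications}

Fix a prime $p$. Ravenel's spectrum $T(n)$ is the bottom summand of $X(k)_{(p)}$ for $p^n\leq k<p^{n+1}$, where $X(k)$ is the Thom spectrum of $\Omega SU(k)\to BU$ \cite[\S 6.5]{ravenel}. These spectra form a sequence of homotopy commutative rings
\begin{equation}\label{eq:tower}
  \mb S_{(p)}=T(0)\to T(1)\to T(2)\to\dots\to\BP,
\end{equation}
and $H_*(T(n);\Zp)=\Zp[t_1,\dots,t_n]$ with $|t_i|=2p^i-2$.

Beardsley and Lawson proved that $T(n)$ is an $\mb E_1$-ring, by identifying it with a minimal skeleton of $\BP$ in associative algebras \cite{beardsley-lawson}. Devalapurkar conjectured that it is an $\mb E_2$-ring \cite[Conjecture 3.1.7]{devalapurkar-thom}, and later that it is a \emph{framed} $\mb E_2$-ring \cite[\S 2.1]{devalapurkar-sen}. The framing is what gives a circle action on topological Hochschild homology relative to $T(n)$. For $n\geq 1$, the only cases of either statement that we know of in the literature are $T(1)$ and $T(2)$ at the prime $2$, which are Thom spectra over $\Omega SU(2)$ and $\Omega Sp(2)$ \cite[\S 3.2]{disk}. We prove both statements in general.

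\begin{thm*}
Let $p$ be any prime. The sequence \eqref{eq:tower} lifts to a sequence of framed $\mb E_2$-rings with colimit $\BP$. For $n\geq 1$, the associative algebra underlying $T(n)$ is the minimal skeleton of Beardsley and Lawson, and $T(n)$ admits no $\mb E_3$-ring structure.
\end{thm*}

This combines Theorem~\ref{thm:main} and Proposition~\ref{prop:notE3}. The statement about $\mb E_3$ is a familiar consequence of Steinberger's calculations, and is included to show that the result is sharp. The theorem also verifies the hypothesis under which Angelini-Knoll and Quigley proved the Segal conjecture for $\THH(T(n))$ \cite{angelini-knoll-quigley}; see Corollary~\ref{cor:segal}.

The following picture motivates the construction, although no proof depends on it. A $p$-complete $\mb E_\infty$-ring that is flat over the sphere has a lift of Frobenius on $\pi_0$; see \cite{lotenberg,szafarczyk} for recent work on this structure. For the monoid algebra $\mb S[x_0,\dots,x_n]$ the lift is $x_i\mapsto x_i^p$. Our deformation is modeled on the lift
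\[
  x_i\mapsto x_i^p+px_{i+1},\qquad x_{n+1}=0,
\]
which describes a quotient of the free $\delta$-ring on $x_0$. Koszul duality converts the term $px_{i+1}$ into the Steenrod operation connecting $t_{i+1}$ to $t_i^p$.

Several of our tools come from earlier work. For $n=0$ there is nothing to deform, and the Koszul dual is Lurie's graded $\mb E_2$-ring built from the cells of $\mb{CP}^\infty$ \cite[\S 3.4]{lurie-rotation}. The relation between the monoid $\mb N$ and symmetric powers of the sphere is classical; see \cite{kuhn,arone-lesh}. The use of even cells to produce $\mb E_2$-maps follows Chadwick--Mandell \cite{chadwick-mandell} and Hahn--Wilson \cite{hahn-wilson}. The framed shearing functor, and the method for making such maps framed, are due to Devalapurkar--Hahn--Lawson--Senger--Wilson \cite{disk}.

\subsection{Outline}

Section~\ref{sec:symmetric} proves the vanishing result in cohomotopy. Section~\ref{sec:graded} describes how a graded commutative algebra is assembled one weight at a time, and identifies the pieces for a polynomial algebra.

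Section~\ref{sec:deforming} combines these to construct the deformation. Section~\ref{sec:dual} passes to Koszul duals, determines their Steenrod operations, and inverts a class to obtain framed $\mb E_2$-rings with the homology of $T(n)$.

Section~\ref{sec:applications} identifies these rings with Ravenel's spectra and draws consequences.

\subsection{Notation and conventions}

We work with $\infty$-categories as in \cite{lurie-ha}. From now on all spectra are $p$-local, including $\mb S$, $\MU$, $X(k)$, and suspension spectra. Homology and cohomology have coefficients in $\Fp$ unless others are shown. At $p=2$, the operation $P^1$ means $Sq^2$.

Let $\zeta_j$ be the conjugate of Milnor's generator $\xi_j$ in the dual Steenrod algebra $\mathcal A_*$. Put $z_j=\zeta_j$ for $p$ odd and $z_j=\zeta_j^2$ for $p=2$. Thus $z_0=1$, $|z_j|=2p^j-2$, and
\[
  \Delta z_j=\sum_{k=0}^j z_k\otimes z_{j-k}^{p^k}.
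\]

A \emph{framed $\mb E_2$-algebra} is a symmetric monoidal functor out of the $\infty$-category of finite disjoint unions of copies of $\mb R^2$ and orientation-preserving embeddings. The category of these is the limit of a local system on $BSO(2)$ whose fiber is the category of $\mb E_2$-algebras \cite[\S 2.1]{disk}.

\section{Symmetric powers}
\label{sec:symmetric}

\subsection{Steinberg summands}

Write $\SP^d(K)$ for the $d$th symmetric power of a pointed space $K$, and $\SP^d$ for the spectrum $\{\SP^d(S^k)\}_k$. Define
\[
  N_d=\SP^d/\SP^{d-1},\qquad L(k)=\Sigma^{-k}N_{p^k},\qquad L(-1)=0.
\]

\begin{thm}[Nakaoka \cite{nakaoka}, Mitchell--Priddy \cite{mitchell-priddy}]\label{thm:mp}
\leavevmode
\begin{enumerate}
\item The spectrum $N_d$ is trivial unless $d$ is a power of $p$. We have $L(0)=\mb S$ and $L(1)\simeq\Sigma^\infty B\Sigma_p$. The spectrum $L(k)$ has no homotopy below degree $2p^k-2-k$, and is rationally trivial for $k\geq 1$.
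\item The Steinberg idempotent $e_k\in\Zp[\GL_k(\Fp)]$ splits off from $\Sigma^\infty_+B(\Fp^k)$ a summand $M(k)\simeq L(k)\oplus L(k-1)$.
\end{enumerate}
\end{thm}

In particular, there is a cofiber sequence
\begin{equation}\label{eq:kappa}
  L(1)\xrightarrow{\kappa}\mb S\to\SP^p.
\end{equation}

\begin{lem}\label{lem:P1}
The operation $P^1\co H^0(\SP^p)\to H^{2p-2}(\SP^p)$ is an isomorphism of one-dimensional vector spaces. The stabilization map
\[
  \Sigma^{2p-2}\mb S\simeq\Sigma^{-2}\Sigma^\infty\big(\SP^p(S^2)/\SP^{p-1}(S^2)\big)\to N_p
\]
is an isomorphism on $H^{2p-2}$.
\end{lem}

\begin{proof}
By \eqref{eq:kappa}, the groups $H^0(\SP^p)$ and $H^{2p-2}(\SP^p)\cong H^{2p-2}(N_p)$ are one-dimensional. Since $\SP^d(S^2)=\mb{CP}^d$, stabilization gives a filtration-preserving map $\Sigma^{-2}\Sigma^\infty\mb{CP}^p\to\SP^p$ of degree one on the bottom cell. Both claims now follow from $P^1y=y^p\neq 0$, where $y$ generates $H^2(\mb{CP}^p)$.
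\end{proof}

We need some standard facts about the mod-$p$ Steinberg module $\St_k$ of $\GL_k=\GL_k(\Fp)$. It is absolutely simple, projective, and self-dual. Its dimension is $p^{k(k-1)/2}$, and it is the trivial module for $k\leq 1$. On a finite-dimensional module $E$, the idempotent $e_k$ has rank $\dim\Hom_{\GL_k}(\St_k,E)$ \cite{mitchell-priddy}. By self-duality, so does the image of $e_k$ under $g\mapsto g^{-1}$. Finally, the restriction of $\St_k$ to the stabilizer of an $a$-dimensional subspace is induced from the module $\St_a\otimes\St_{k-a}$ over the Levi subgroup $\GL_a\times\GL_{k-a}$ \cite[\S 1]{reeder}.

\subsection{Cohomotopy}

We use the Segal conjecture in the following form.

\begin{thm}[Adams--Gunawardena--Miller \cite{agm}, Carlsson \cite{carlsson}]\label{thm:segal}
For an elementary abelian $p$-group $V$, the map
\[
  \bigoplus_{W\leq V}\Sigma^\infty_+B(V/W)\to F(\Sigma^\infty_+BV,\mb S^\wedge_p)
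\]
is a $p$-completion. Its $W$-component is adjoint to the stable cohomotopy class of $B(V/W\times V)$ defined by the finite $(V/W\times V)$-set $V/W$.
\end{thm}

An automorphism $g$ of $V$ carries the set $V/W$, with its action, to the set $V/gW$. The map in the theorem therefore commutes up to homotopy with each element of $\GL(V)$.

\begin{prop}\label{prop:vanishing}
For every $d\geq 1$, we have $[N_d,\Sigma^2\mb S]=0$.
\end{prop}

\begin{proof}
This is clear unless $d=p^k$ with $k\geq 1$. In that case $L(k)$ is rationally trivial, while the fiber of $\mb S\to\mb S^\wedge_p$ is rational. The group in question is therefore $\pi_{k-2}F(L(k),\mb S^\wedge_p)$.

Let $\ell_k$, $m_k$, and $f_k$ be the Poincar\'e series of the homology of $L(k)$, $M(k)$, and $F(L(k),\mb S^\wedge_p)$. We claim that $f_k=m_k$ for all $k\geq 0$.

Take $V=\Fp^k$ with $k\geq 1$. By Theorems~\ref{thm:mp} and~\ref{thm:segal}, the series $f_k+f_{k-1}$ counts the multiplicity of $\St_k$ in $\bigoplus_W H_*B(V/W)$. The terms with $\dim W=a$ form the module induced from the stabilizer of one such $W$. By Frobenius reciprocity, they contribute
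\[
  \Hom_{\GL_a\times\GL_{k-a}}\big(\St_a\otimes\St_{k-a},\,H_*B(\Fp^{k-a})\big),
\]
where $\GL_a$ acts trivially on the target. For $a\geq 2$ this is zero, because $\St_a$ is simple and nontrivial. For $a=0$ and $a=1$ its Poincar\'e series is $m_{k-a}$. Thus
\[
  f_k+f_{k-1}=m_k+m_{k-1}.
\]
Since $f_0=m_0=1$, the claim follows by induction.

We have $2p^j-2-j\geq j$ for all $j\geq 0$, so $f_k=\ell_k+\ell_{k-1}$ has no terms of degree less than $k-1$. By Theorem~\ref{thm:segal}, the spectrum $F(L(k),\mb S^\wedge_p)$ is connective and its homotopy groups are finitely generated $\mb Z_p$-modules. The Hurewicz theorem now shows that they vanish below degree $k-1$.
\end{proof}

\section{Graded algebras}
\label{sec:graded}

\subsection{Indecomposables}

Let $\cC$ be a stable, presentably symmetric monoidal $\infty$-category with unit $\one$. We give $\mb N$-graded objects of $\cC$ the Day convolution product, and call the grading \emph{weight}.

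\begin{defn}
A \emph{connected algebra} in $\cC$ is an $\mb N$-graded $\mb E_\infty$-algebra $A=(A_m)_{m\geq 0}$ for which $\one\to A_0$ is an equivalence. It has a canonical augmentation, whose fiber $\ol A$ is the part of positive weight.
\end{defn}

Augmented $\mb E_\infty$-algebras are tensored over pointed spaces, and we write $K\odot A$ for the tensor. This preserves colimits in $K$, so it takes wedges to tensor products. The algebra $S^2\odot A$ is the twofold bar construction on $A$.

Write $Q(A)$ for the derived indecomposables. The functor $Q$ is left adjoint to the trivial square-zero extension functor, it satisfies $Q(\Sym E)\simeq E$ on free algebras, and there is a natural map $\ol A\to Q(A)$. Since $Q(S^k\odot A)\simeq\Sigma^kQ(A)$, we get natural maps
\[
  \sigma_k\co\Sigma^{-k}\,\ol{S^k\odot A}\to Q(A).
\]
These exhibit $Q(A)$ as the colimit over $k$ \cite{bm-taq}. (Both sides preserve sifted colimits, and for free algebras the claim holds because $\colim_k\Sigma^{-k}\Sym^j(\Sigma^kE)=0$ when $j\geq 2$.) Any symmetric monoidal colimit-preserving functor out of $\cC$ commutes with $\Sym$, $\odot$, $Q$, and the maps $\sigma_k$.

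\subsection{Cells of a given weight}

\begin{defn}\label{def:attach}
Suppose that $A$ is a connected algebra, that $m\geq 1$, and that $f\co A_m\to X$ is a map in $\cC$. Let $E$ be the fiber of $f$, placed in weight $m$. Define $A\langle f\rangle$ by the pushout of algebras
\[
  \xymatrix{
    \Sym(E)\ar[r]\ar[d] & A\ar[d]\\
    \one\ar[r] & A\langle f\rangle.
  }
\]
\end{defn}

This pushout is the realization of the bar construction $A\otimes\Sym(E)^{\otimes\bullet}$. In weights less than $m$ the simplicial object is constant, and in weight $m$ it is $A_m\oplus E^{\oplus\bullet}$, which computes the cofiber of $E\to A_m$. Hence $A\to A\langle f\rangle$ is an equivalence in weights less than $m$, and is the map $f$ in weight $m$.

\begin{lem}\label{lem:weights}
Suppose that $A$ is the colimit of a sequence $\one=A^0\to A^1\to\cdots$ with $A^m=A^{m-1}\langle f_m\rangle$, where $f_m$ is a map out of $A^{m-1}_m$. Then there are cofiber sequences
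\[
  A^{m-1}_m\xrightarrow{f_m}A_m\to Q(A)_m.
\]
Every connected algebra is the colimit of such a sequence.
\end{lem}

\begin{proof}
The $m$th step changes $Q$ only in weight $m$. Thus $Q(A^{m-1})_m=0$ and $Q(A^m)_m\simeq Q(A)_m$; we also have $A^m_m\simeq A_m$. Both $(-)_m$ and $Q(-)_m$ take the square defining $A^m$ to a pushout, and the natural map between them is an equivalence on $\Sym(E)$ and on $\one$. Comparing cofibers gives the first claim.

For the second, suppose that $A^{m-1}\to A$ is an equivalence in weights less than $m$, and let $f_m$ be its weight-$m$ part. The canonical nullhomotopy on the fiber of $f_m$ extends this to a map $A^{m-1}\langle f_m\rangle\to A$ that is an equivalence in weights at most $m$.
\end{proof}

\subsection{Polynomial algebras}

Let $P(n)=\mb S[x_0,\dots,x_n]$ be the spherical monoid algebra of $\mb N^{n+1}$. We give $x_i$ weight $p^i$. We also use a second grading, called \emph{length}, in which each $x_i$ has length one. Then $P(n)$ is a connected algebra in length-graded spectra. We write $(-)_{m,d}$ for the part of weight $m$ and length $d$.

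\begin{lem}\label{lem:polynomial}
\leavevmode
\begin{enumerate}
\item The object $Q(P(n))$ is the sum, over $0\leq i\leq n$ and $d\geq 1$, of a copy of $N_d$ in weight $dp^i$ and length $d$. The map $\ol{P(n)}\to Q(P(n))$ is an equivalence in length one.
\item The object $S^2\odot P(n)$ is a sum of spheres, with one copy of $\Sigma^{2d}\mb S$ for each monomial of length $d$. On the summand indexed by $x_i^d$, the map $\sigma_2$ is the stabilization map $\Sigma^{2d-2}\mb S\to N_d$.
\item With the coproduct induced by the pinch map of $S^2$, the homology $H_*(S^2\odot P(n);\Zp)$ is the divided power Hopf algebra $\Gamma[y_0,\dots,y_n]$. Here $y_i$ has degree $2$ and weight $p^i$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $P(n)$ is the coproduct of the $\mb S[x_i]$, so it suffices to treat one variable. For a finite pointed set $K$, the length-$d$ part of $K\odot\mb S[x]$ is naturally
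\[
  \Sigma^\infty(K^{\wedge d}/\Sigma_d)=\Sigma^\infty\big(\SP^d(K)/\SP^{d-1}(K)\big)
\]
for $d\geq 1$, with product given by concatenation. Geometric realization extends this formula to finite pointed simplicial sets. Taking $K=S^k$ and passing to the colimit proves (1), and taking $K=S^2$ proves (2).

The product in (3) is the Pontryagin product of $\SP^\infty(S^2)=\mb{CP}^\infty$. The pinch map induces a map $\mb{CP}^\infty\to\mb{CP}^\infty\times\mb{CP}^\infty$ homotopic to the diagonal. In both spaces the length filtration is the filtration by even skeleta, so the Hopf algebra is $H_*(\mb{CP}^\infty;\Zp)=\Gamma[y]$.
\end{proof}

\begin{rmk}\label{rmk:monomials}
For $i\geq 1$, the only monomials of weight $p^i$ and length at most $p$ are $x_i$ and $x_{i-1}^p$. Indeed, in any monomial of weight $p^i$ other than $x_i$, the variable of smallest index has exponent divisible by $p$.
\end{rmk}

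\section{Deforming polynomial algebras}
\label{sec:deforming}

\subsection{Filtered towers}

In order to treat all $n$ at once, we work with \emph{towers} of spectra $\cdots\to Y(1)\to Y(0)$, under the levelwise tensor product. We can regard $P(n)$ as the suspension spectrum of the pointed monoid consisting of the monomials and $0$. Setting $x_{n+1}=0$ then defines maps $P(n+1)\to P(n)$, which make $P$ a connected algebra in length-graded towers.

A \emph{filtered} object $Y$ is a sequence $F_0Y\to F_1Y\to\cdots$. We put $F_{-1}Y=0$, $\gr_dY=F_dY/F_{d-1}Y$, and $F_\infty Y=\colim_dF_dY$. For Day convolution, the functors $\gr$ and $F_\infty$ are symmetric monoidal and preserve colimits \cite[\S 3]{lurie-rotation}. We regard the grading on $\gr Y$ as length.

Let $\mb S[j,e]$ be the filtered tower for which $F_d\mb S[j,e](n)$ is $\mb S$ if $n\geq j$ and $d\geq e$, and is zero otherwise, with identity maps between the nonzero terms. For any filtered tower $Y$,
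\begin{equation}\label{eq:maps}
  \Map(Y,\mb S[j,e])\simeq\Map\big(F_\infty Y(j)/F_{e-1}Y(j),\,\mb S\big).
\end{equation}
To see this, note that $\mb S[j,e]$ is right Kan extended from level $j$ of the tower. At that level it is the fiber of a map from the constant filtered object $\mb S$ to the right Kan extension of $\mb S$ from filtration $e-1$. Similarly, a map $\gr Y\to\gr\mb S[j,e]$ is the same as a map $\gr_eY(j)\to\mb S$. Under \eqref{eq:maps}, passing to associated graded objects is restriction to $\gr_eY(j)$.

\begin{lem}\label{lem:extend}
Suppose that $\gr_dY=0$ for $d$ large, and that $[\gr_dY(n),\Sigma\mb S]=0$ for all $d$ and $n$. Then for $c\geq e$, any map $F_cY(j)/F_{e-1}Y(j)\to\mb S$ is the restriction of a map $Y\to\mb S[j,e]$.
\end{lem}

\begin{proof}
The obstruction to extending from $F_{d-1}Y(j)/F_{e-1}Y(j)$ to $F_dY(j)/F_{e-1}Y(j)$ lies in $[\gr_dY(j),\Sigma\mb S]$. After finitely many extensions we can apply \eqref{eq:maps}.
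\end{proof}

\subsection{The deformation}

\begin{thm}\label{thm:deformation}
There is a connected algebra $\wt A$ in filtered towers such that
\begin{enumerate}
\item $\gr\wt A\simeq P$ as connected algebras in length-graded towers, and
\item $F_pQ(\wt A(n))_{p^i}\simeq\SP^p$ whenever $1\leq i\leq n$.
\end{enumerate}
\end{thm}

\begin{proof}
Use Lemma~\ref{lem:weights} to write $P$ as the colimit of algebras $P^m=P^{m-1}\langle g_m\rangle$. We construct algebras $\wt A^m=\wt A^{m-1}\langle f_m\rangle$, together with compatible equivalences $\gr\wt A^m\simeq P^m$, beginning with $\wt A^0=\one$.

Suppose that $\wt A^{m-1}$ has been constructed, and let $Y=\wt A^{m-1}_m$. By Lemma~\ref{lem:weights} there are cofiber sequences
\begin{equation}\label{eq:latching}
  \gr_dY(n)\xrightarrow{g_m}P(n)_{m,d}\to Q(P(n))_{m,d}.
\end{equation}
The middle term is a finite sum of copies of $\mb S$, and the last term is either $N_d$ or zero. Both vanish for $d>m$. In the exact sequence
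\[
  [P(n)_{m,d},\Sigma\mb S]\to[\gr_dY(n),\Sigma\mb S]\to[Q(P(n))_{m,d},\Sigma^2\mb S],
\]
the first group is zero because $\pi_{-1}\mb S=0$, and the last is zero by Proposition~\ref{prop:vanishing}. Therefore Lemma~\ref{lem:extend} applies to $Y$.

For each of the finitely many monomials $\mu$ of weight $m$ in $x_0,x_1,\dots$, let $e(\mu)$ be its length and $j(\mu)$ the largest index of a variable dividing it. The filtered tower
\[
  X=\bigoplus_\mu\mb S[j(\mu),e(\mu)]
\]
has $\gr X\simeq P_m$. The $\mu$-component of $g_m$ is a map $\gr_{e(\mu)}Y(j(\mu))\to\mb S$. By Lemma~\ref{lem:extend} it is the associated graded of a map $f_\mu\co Y\to\mb S[j(\mu),e(\mu)]$.

We choose the $f_\mu$ arbitrarily, except when $m=p^i$ with $i\geq 1$ and $\mu=x_i$. In that case \eqref{eq:latching}, Lemma~\ref{lem:polynomial}(1), and Remark~\ref{rmk:monomials} show that $\gr_dY=0$ for $d<p$. In particular, $g_m$ imposes no condition on $f_{x_i}$. They also give a cofiber sequence
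\[
  F_pY(i)\xrightarrow{g_m}\mb S\{x_{i-1}^p\}\to\Sigma L(1).
\]
The second map is null because $\pi_0\Sigma L(1)=0$. We may therefore identify $F_pY(i)$ with $\mb S\oplus L(1)$ in such a way that $g_m$ is the projection. Using Lemma~\ref{lem:extend} with $e=1$ and $c=p$, choose $f_{x_i}$ to extend
\[
  (0,\kappa)\co\mb S\oplus L(1)\to\mb S,
\]
where $\kappa$ is the map in \eqref{eq:kappa}.

Let $f_m\co Y\to X$ have components $f_\mu$, and put $\wt A^m=\wt A^{m-1}\langle f_m\rangle$. The functor $\gr$ commutes with the construction in Definition~\ref{def:attach}, and $\gr f_m\simeq g_m$. Hence $\gr\wt A^m\simeq P^m$ under $P^{m-1}$. This completes the induction, and $\wt A=\colim\wt A^m$ satisfies (1).

By Lemma~\ref{lem:weights}, $Q(\wt A)_m$ is the cofiber of $f_m$. For $m=p^i$, at level $i$ and in filtration $p$, the map $f_m$ is
\[
  \mathrm{id}\oplus\kappa\co\mb S\oplus L(1)\to\mb S\{x_{i-1}^p\}\oplus\mb S\{x_i\},
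\]
whose cofiber is $\SP^p$. This proves (2) for $n=i$. For $n>i$, the map $Q(\wt A(n))\to Q(\wt A(i))$ is an equivalence in weight $p^i$, since this is true on associated graded objects.
\end{proof}

Fix such an algebra $\wt A$, and let $A(n)=F_\infty\wt A(n)$. These form a tower of connected algebras in spectra.

\subsection{The twofold bar construction}

The deformation has no effect on integral homology, but it does change the Steenrod operations in the bar construction.

\begin{prop}\label{prop:bar}
Let $B=S^2\odot A(n)$.
\begin{enumerate}
\item Each $B_m$ is a finite spectrum, and $H_*(B;\Zp)\cong\Gamma[y_0,\dots,y_n]$ as a weight-graded Hopf algebra.
\item For $1\leq i\leq n$, the operation $P^1\co H^2(B_{p^i})\to H^{2p}(B_{p^i})$ is an isomorphism of one-dimensional vector spaces.
\end{enumerate}
\end{prop}

\begin{proof}
The object $S^2\odot\wt A(n)$ is a filtration of $B$ with associated graded $S^2\odot P(n)$. By Lemma~\ref{lem:polynomial}(2), each $B_m$ is therefore finite with even cells, and $F_dB_m$ is its $2d$-skeleton.

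Each $A(n)_m$ is a finite sum of copies of $\mb S$, so $H\Zp\otimes A(n)$ is a discrete graded commutative ring. It has a filtration, finite in each weight, with associated graded ring $\Zp[x_0,\dots,x_n]$. It is therefore polynomial on lifts of the $x_i$. A discrete $\mb E_\infty$-algebra is determined by its underlying ring, so
\[
  H\Zp\otimes A(n)\simeq H\Zp\otimes P(n)
\]
as connected algebras in $H\Zp$-modules. Base change commutes with $K\odot(-)$, naturally in $K$, and so (1) follows from Lemma~\ref{lem:polynomial}(3).

For (2), consider the map
\[
  \sigma_2\co\Sigma^{-2}F_pB_{p^i}\to F_pQ(\wt A(n))_{p^i}\simeq\SP^p.
\]
By Lemma~\ref{lem:polynomial} and Remark~\ref{rmk:monomials}, each side has only two nonzero filtration quotients. On $\gr_1$ the map is an equivalence $\mb S\to\mb S$. On $\gr_p$ it is the stabilization map $\Sigma^{2p-2}\mb S\to N_p$. By Lemma~\ref{lem:P1}, the map $\sigma_2$ is an isomorphism on $H^0$ and on $H^{2p-2}$, and $P^1$ is an isomorphism between these groups. Since $F_pB_{p^i}\to B_{p^i}$ is an isomorphism on cohomology through degree $2p$, this proves (2).
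\end{proof}

\section{Dual algebras}
\label{sec:dual}

\subsection{Koszul duals}

We use the description of Koszul duality by one-point compactification; compare \cite{ayala-francis}. Let $U$ be a finite disjoint union of copies of $\mb R^2$. Its one-point compactification $U^+$ is a wedge of $2$-spheres. An embedding $U\to U'$ gives a collapse map $(U')^+\to U^+$, and disjoint unions go to wedges. Thus $U\mapsto U^+\odot A(n)$ is a contravariant symmetric monoidal functor to $\mb N$-graded spectra. By Proposition~\ref{prop:bar} its values are finite in each weight.

On such objects the weightwise dual, $(DX)_m=F(X_m,\mb S)$, is symmetric monoidal. It follows that
\[
  U\mapsto D(U^+\odot A(n))
\]
is a framed $\mb E_2$-algebra in graded spectra, and that the tower $A$ gives a direct system of these. We regard them as $\mb Z$-graded, with zero in negative weights.

The \emph{shearing} functor $(X_m)\mapsto(\Sigma^{2m}X_m)$ on $\mb Z$-graded spectra is framed $\mb E_2$-monoidal \cite[\S 3.2]{disk}, and so it preserves framed $\mb E_2$-algebras.

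\begin{defn}
Let $R(0)\to R(1)\to\cdots$ be the sequence of graded framed $\mb E_2$-rings obtained by shearing these duals. Thus
\[
  R(n)_m=\Sigma^{2m}F\big((S^2\odot A(n))_m,\,\mb S\big).
\]
\end{defn}

The dual of a divided power coalgebra is a polynomial algebra. Proposition~\ref{prop:bar} therefore gives
\begin{equation}\label{eq:HR}
  H_*(R(n);\Zp)\cong\Zp[u_0,\dots,u_n],
\end{equation}
where $u_i$ is dual to $y_i$ and has weight $p^i$ and degree $2p^i-2$. The homology in this weight and degree has rank one, so $u_i$ is determined up to a unit. The map $R(i)\to R(n)$ is an equivalence in weight $p^i$ for $n\geq i$, as one sees from the length filtration. We may therefore choose the $u_i$ compatibly in $n$. Since $R(0)_1\simeq\mb S$, the class $u_0$ comes from $\pi_0R(0)_1$.

\subsection{Steenrod operations}

\begin{prop}\label{prop:coaction}
After multiplying $u_1,u_2,\dots$ by units, the coaction of $\mathcal A_*$ on $H_*R(n)$ is given by
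\[
  \psi(u_i)=\sum_{j=0}^i z_j\otimes u_{i-j}^{p^j}.
\]
\end{prop}

\begin{proof}
The multiplication of $S^2\odot A(n)$ dualizes to maps of spectra
\[
  R(n)_{a+b}\to R(n)_a\otimes R(n)_b\qquad(a,b>0).
\]
In each positive weight, the common kernel of these maps on homology is a subcomodule. It is dual to the indecomposables of the mod-$p$ divided power algebra, so it has as a basis the elements $u_k^{p^j}$ of that weight. Applying this in weight $p^i$ gives
\[
  \psi(u_i)=\sum_{j=0}^i a_{i,j}\otimes u_{i-j}^{p^j}
\]
for some $a_{i,j}\in\mathcal A_*$ of degree $2p^j-2$, with $a_{i,0}=1$.

The classes $u_i$ and $u_{i-1}^p$ span the two groups in Proposition~\ref{prop:bar}(2). Spanier--Whitehead duality changes $P^1$ only by a sign, so $a_{i,1}\neq 0$. In degree $2p-2$ the algebra $\mathcal A_*$ is spanned by $z_1$. By rescaling $u_1,u_2,\dots$ in turn, we can arrange that $a_{i,1}=z_1$ for all $i\geq 1$.

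The coaction is multiplicative and coassociative, and hence
\[
  \Delta a_{i,j}=\sum_{k=0}^j a_{i,k}\otimes a_{i-k,j-k}^{p^k}.
\]
Let $j\geq 2$, and suppose that $a_{i,k}=z_k$ for all $k<j$ and all $i\geq k$. Comparison with the formula for $\Delta z_j$ shows that $a_{i,j}-z_j$ is primitive. The primitives of $\mathcal A_*$ are dual to the indecomposables of the Steenrod algebra, which lie in degrees $1$ and $2(p-1)p^s$ for $s\geq 0$. The degree $2(p-1)(1+p+\dots+p^{j-1})$ is not among these. Therefore $a_{i,j}=z_j$.
\end{proof}

\subsection{Localization}

It remains to remove the extra generator $u_0$. We do this by inverting it and taking weight zero. The next lemma is the graded form of a standard construction.

\begin{lem}\label{lem:localize}
Let $R$ be a $\mb Z$-graded $\mb E_2$-ring and $u\in\pi_0R_1$. There is a map of graded $\mb E_2$-rings $R\to R[u^{-1}]$ whose target is the telescope of multiplication by $u$. For any graded $\mb E_2$-ring $E$, the map
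\[
  \Map(R[u^{-1}],E)\to\Map(R,E)
\]
is the inclusion of the components on which $u$ becomes invertible.
\end{lem}

\begin{proof}
The functor $R\mapsto\LMod_R$ embeds graded $\mb E_2$-rings fully faithfully in presentably monoidal categories linear over graded spectra. Its right adjoint takes the graded endomorphisms of the unit \cite[\S\S 4.8.5, 5.1.2]{lurie-ha}.

View $u$ as a map from the unit of $\LMod_R$ to a weight shift of the unit. Tensoring with it defines a telescope $M\to M[u^{-1}]$ for each module $M$, which inverts $u$ on homotopy groups. This is the localization onto the modules on which $u$ acts invertibly. Its kernel is closed under colimits, desuspensions, and weight shifts. The unit generates $\LMod_R$ under these operations, so the kernel is a two-sided tensor ideal.

The local modules therefore form a monoidal localization of $\LMod_R$, linear over graded spectra \cite[2.2.1.9]{lurie-ha}. A colimit-preserving linear monoidal functor out of $\LMod_R$ factors through this localization precisely when it inverts $u$, and it then does so uniquely. The weight shifts of the new unit $R[u^{-1}]$ are compact generators. Hence the localization is the category of modules over the endomorphism $\mb E_2$-ring of its unit, whose underlying object is $R[u^{-1}]$. Full faithfulness gives the stated universal property.
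\end{proof}

\begin{cor}\label{cor:framedlocal}
The sequence $R(0)[u_0^{-1}]\to R(1)[u_0^{-1}]\to\cdots$ lifts to a sequence of graded framed $\mb E_2$-rings.
\end{cor}

\begin{proof}
Sequences of graded framed $\mb E_2$-rings are the sections of a local system on $BSO(2)$, whose fiber $\mathcal D$ is the category of sequences of graded $\mb E_2$-rings. The section $R=R(\bullet)$ gives a local system of undercategories with fiber $\mathcal D_{R/}$. By Lemma~\ref{lem:localize}, the object $R\to R[u_0^{-1}]$ of this fiber has a contractible space of automorphisms. Since $BSO(2)$ is simply connected, the objects equivalent to this one, and the equivalences between them, form a local subsystem. Its fibers are contractible, so it has a section.
\end{proof}

Passing to weight zero is lax symmetric monoidal, which allows the following definition.

\begin{defn}
Let $T_n$ be the framed $\mb E_2$-ring $R(n)[u_0^{-1}]_0$, and let $T_\infty=\colim_nT_n$.
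\end{defn}

\begin{thm}\label{thm:homology}
For $0\leq n\leq\infty$, the ring $T_n$ is connective, and $H_*(T_n;\Zp)$ is polynomial on classes $t_i$ of degree $2p^i-2$, one for each integer $1\leq i\leq n$. The unital map $T_n\to H\Fp$ induces an injection $H_*T_n\to\mathcal A_*$ sending $t_i$ to $z_i$.
\end{thm}

\begin{proof}
It suffices to treat finite $n$, with generators compatible in $n$. The spectrum $T_n$ is the colimit of the $R(n)_m$ under multiplication by $u_0$. These are finite spectra with homology in nonnegative degrees, so $T_n$ is connective. By \eqref{eq:HR}, its homology is polynomial on the classes $t_i=u_iu_0^{-p^i}$.

The class $u_0$ is spherical, so Proposition~\ref{prop:coaction} gives
\[
  \psi(t_i)=\sum_{j=0}^i z_j\otimes t_{i-j}^{p^j},\qquad t_0=1.
\]
The map $H_*T_n\to\mathcal A_*$ is the ring homomorphism $(1\otimes\epsilon)\psi$, where $\epsilon$ is the projection to $H_0T_n=\Fp$. It sends $t_i$ to $z_i$, and the $z_i$ are algebraically independent.
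\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Cell structures}

To compare $T_n$ with $T(n)$ we need maps out of $T_n$, and these come from cell structures. An \emph{$\mb E_r$-cell of dimension $d$} is attached by coning off a map from the free $\mb E_r$-ring on $\Sigma^{d-1}\mb S$. The next lemma is a case of the method of lifting cells used in \cite{beardsley-lawson}; we give a direct proof.

\begin{lem}\label{lem:cells}
Let $T$ be a connective $\mb E_2$-ring such that $H_*(T;\Zp)$ is polynomial on classes $t_i$ of positive even degree, with finitely many in each degree.
\begin{enumerate}
\item As an $\mb E_1$-ring, $T$ has a cell structure with one cell of dimension $-1+\sum_{i\in I}(|t_i|+1)$ for each nonempty finite set $I$ of indices.
\item As an $\mb E_2$-ring, $T$ has a cell structure with cells only in positive even dimensions.
\end{enumerate}
\end{lem}

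\begin{proof}
Let $r$ be $1$ or $2$. If $C$ is a connective $\mb E_r$-ring with $\pi_0C=\Zp$, then $H\Zp\otimes C$ is augmented by truncation. Let $I_r(C)$ be its derived $\mb E_r$-indecomposables. Attaching a $d$-cell to $C$ attaches a cell $\Sigma^dH\Zp$ to $I_r(C)$. Moreover, $\Sigma^rI_r(C)$ is the reduced $r$-fold bar construction on $H\Zp\otimes C$ \cite{bm-iterated}.

For a map $C\to C'$ of such rings, the cofibers $C'/C$ and $I_r(C')/I_r(C)$ have their first nonzero homotopy groups in the same degree, and these groups are naturally isomorphic. To see this, let $J$ and $J'$ be the augmentation ideals, which have homotopy in positive degrees. The Hurewicz theorem compares $C'/C$ with $J'/J$; say that these begin in degree $d$. The reduced bar construction has a filtration with quotients $(\Sigma J)^{\otimes k}$ for $k\geq 1$. For $k\geq 2$ the cofiber of $(\Sigma J)^{\otimes k}\to(\Sigma J')^{\otimes k}$ begins in degree at least $d+3$. Thus the cofiber of the bar constructions begins with $\pi_d(J'/J)$ in degree $d+1$. We apply this $r$ times.

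Next we calculate $I_r(T)$. The multiplicative spectral sequence for $\pi_*\Barc(H\Zp\otimes T)$ has $E^2$-term
\[
  \Tor^{\Zp[t_i]}(\Zp,\Zp)=\Lambda[\sigma t_i].
\]
It is generated in filtration one, so it collapses. The squares and anticommutators of the $\sigma t_i$ have positive even degree and filtration at most one, and are therefore zero. Thus the abutment is an exterior algebra. The spectral sequence for the second bar construction then has $E^2$-term $\Gamma[\sigma^2t_i]$, which is free and concentrated in even total degrees. Hence $\pi_*I_r(T)$ is free over $\Zp$, on generators in the dimensions claimed for the cells. All of these dimensions are at least two.

Start with $C^1=\mb S$. Suppose that we have $C^{d-1}\to T$ such that $\pi_*I_r(C^{d-1})$ maps isomorphically onto the part of $\pi_*I_r(T)$ below degree $d$. The comparison above shows that $\pi_j(T/C^{d-1})=0$ for $j<d$, and that $\pi_d(T/C^{d-1})\cong\pi_dI_r(T)$. A basis of this group specifies $d$-cells to attach to $C^{d-1}$, together with an extension of the map to $T$. The resulting map $C^d\to T$ satisfies the inductive hypothesis. In the colimit we obtain an equivalence.
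\end{proof}

The next argument is the one used for $\MU$ in \cite{chadwick-mandell} and \cite[\S 4]{disk}.

\begin{cor}\label{cor:evenmaps}
Let $T$ be as in Lemma~\ref{lem:cells}, and let $E$ be an $\mb E_2$-ring with homotopy in even degrees. Then there is an $\mb E_2$-map $T\to E$. If $T$ and $E$ are framed, every such map lifts to a map of framed $\mb E_2$-rings.
\end{cor}

\begin{proof}
The even cell structure expresses $\Map_{\mb E_2}(T,E)$ as the limit of a tower of fibrations. Each fiber is nonempty, because attaching maps land in odd homotopy groups of $E$. Each fiber is then a product of spaces $\Omega^{\infty+d}E$ with $d$ even. By induction, the odd homotopy groups of each stage vanish at every basepoint, and the maps in the tower are surjective on all homotopy groups and on components. The limit is therefore nonempty and has no odd homotopy groups.

Framed maps are the sections of a fibration over $BSO(2)=\mb{CP}^\infty$ with fiber $\Map_{\mb E_2}(T,E)$. Each component of the fiber determines a subfibration with simply connected fibers. The obstructions to a section of it lie in the groups $H^{k+1}(\mb{CP}^\infty;\pi_k)$, where $\pi_k$ is the $k$th homotopy group of the component. These vanish for both parities of $k$.
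\end{proof}

\subsection{$T(n)$ as a framed $\mb E_2$-ring}

We recall what we need about Ravenel's spectra from \cite[\S 6.5]{ravenel} and \cite[\S 1.3]{hopkins}. Write $X_n=X(p^{n+1}-1)$. There are maps of $\mb E_2$-rings $X_n\to X_{n+1}\to\MU$. The cofiber of $X_n\to\MU$ begins in degree $2p^{n+1}-2$, so this map is $(2p^{n+1}-3)$-connected. Quillen's idempotent restricts to each $X_n$ and splits off $T(n)$. The projections are maps of homotopy ring spectra, and they fit into a homotopy commutative diagram
\begin{equation}\label{eq:retractions}
  \vcenter{\xymatrix{
    X_n\ar[r]\ar[d]_{q_n} & X_{n+1}\ar[r]\ar[d]_{q_{n+1}} & \MU\ar[d]^q\\
    T(n)\ar[r] & T(n+1)\ar[r] & \BP.
  }}
\end{equation}
The unital maps to $H\Fp$ identify $H_*T(n)$ with $\Fp[z_1,\dots,z_n]$, and $H_*\BP$ with $\Fp[z_1,z_2,\dots]$.

Following \cite{beardsley-lawson}, a \emph{minimal $k$-skeleton} of an associative algebra $E$ is a $(k+1)$-connected map $C\to E$ such that maps out of $C$ lift along all $k$-connected maps of algebras. Minimal $k$-skeleta are unique up to equivalence over $E$ \cite[\S 3.3]{beardsley-lawson}.

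The spectrum $\BP$ has a framed $\mb E_2$-structure compatible with the $\mb E_4$-structure of Basterra and Mandell \cite{bm-bp}; see \cite[\S 4]{disk}. The following theorem applies to this structure in particular.

\begin{thm}\label{thm:main}
Give $\BP$ any framed $\mb E_2$-structure refining its usual multiplication. There is an equivalence of framed $\mb E_2$-rings $T_\infty\simeq\BP$, and there are equivalences of homotopy ring spectra $T_n\simeq T(n)$, which identify
\[
  T_0\to T_1\to T_2\to\dots\to T_\infty
\]
with the sequence \eqref{eq:tower} up to homotopy. Thus \eqref{eq:tower} lifts to a sequence of framed $\mb E_2$-rings with colimit $\BP$.

For $n\geq 1$, the underlying map of associative algebras $T(n)\to\BP$ is a minimal $(2p^{n+1}-4)$-skeleton.
\end{thm}

\begin{proof}
Any unital map $T_n\to T(n)$ commutes with the unital maps to $H\Fp$. By Theorem~\ref{thm:homology}, it is therefore an isomorphism on mod-$p$ homology. Both spectra are connective and of finite type over $\Zp$, so the map is an equivalence. The same holds for any unital map $T_\infty\to\BP$.

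By Corollary~\ref{cor:evenmaps} there is an $\mb E_2$-map $h\co T_\infty\to\MU$. Chadwick and Mandell show that every map of homotopy rings from $\MU$ to an $\mb E_2$-ring with even homotopy lifts to an $\mb E_2$-map \cite{chadwick-mandell}; we apply this to $q$. Then $qh\co T_\infty\to\BP$ is an equivalence of $\mb E_2$-rings. By Corollary~\ref{cor:evenmaps}, it lifts to an equivalence of framed $\mb E_2$-rings.

We have $T_0\simeq\mb S$. For $n\geq 1$, Lemma~\ref{lem:cells} builds $T_n$ from $\mb E_1$-cells of dimension at most
\[
  -1+\sum_{i=1}^n(2p^i-1)\leq 2\,\frac{p^{n+1}-p}{p-1}\leq 2p^{n+1}-4.
\]
By induction over these cells, $\mb E_1$-maps out of $T_n$ lift along $(2p^{n+1}-4)$-connected maps, and lifts along $(2p^{n+1}-3)$-connected maps are unique up to homotopy.

In particular, the restriction of $h$ to $T_n$ lifts to an $\mb E_1$-map $h_n\co T_n\to X_n$. The composite $q_nh_n\co T_n\to T(n)$ is a map of homotopy ring spectra, and is an equivalence by the first paragraph. The two maps $T_n\to X_{n+1}$ obtained from $h_n$ and $h_{n+1}$ lift the same map to $\MU$, so they are homotopic. Together with \eqref{eq:retractions}, this shows that the equivalences $q_nh_n$ and $qh$ commute up to homotopy with the maps in the two sequences.

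Finally, the cofiber of $T_n\to T_\infty$ has homology beginning in degree $2p^{n+1}-2$, so this map is $(2p^{n+1}-3)$-connected. With the lifting property above, this makes it a minimal $(2p^{n+1}-4)$-skeleton.
\end{proof}

\begin{rmk}
By uniqueness of minimal skeleta, the associative algebra underlying $T_n$ is the one constructed in \cite{beardsley-lawson}, whatever choices are made in Theorem~\ref{thm:deformation}. We make no uniqueness claim for the $\mb E_2$-structure. The maps $h_n$ are constructed only as $\mb E_1$-maps, and we do not address the further question of whether $T(n)$ admits an $\mb E_2$-map to $X(p^n)$.
\end{rmk}

\subsection{Topological Hochschild homology}

Angelini-Knoll and Quigley proved the following statement under the assumption that the canonical maps $T(n)\to\BP$ are maps of $\mb E_2$-rings \cite[Theorem 1.1(b)]{angelini-knoll-quigley}. Theorem~\ref{thm:main} shows that the assumption holds.

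\begin{cor}\label{cor:segal}
For all $p$ and $n$, the Frobenius map $\THH(T(n))\to\THH(T(n))^{tC_p}$ is an equivalence after $p$-completion.
\end{cor}

Hochschild homology relative to a framed $\mb E_2$-ring carries a circle action \cite[\S 2.3]{disk}. We therefore also obtain the following structure, which was anticipated in \cite{devalapurkar-sen}.

\begin{cor}
For any $T(n)$-linear $\infty$-category $\mathcal D$, the spectrum
\[
  \THH(\mathcal D/T(n))=\THH(\mathcal D)\otimes_{\THH(T(n))}T(n)
\]
has a natural action of the circle.
\end{cor}

\subsection{Higher commutativity}

We end by recording that $\mb E_2$ is the best possible. The argument is the one known for the spectra $X(k)$; see \cite[\S 3.1]{devalapurkar-thom}.

\begin{prop}\label{prop:notE3}
For $1\leq n<\infty$, the spectrum $T(n)$ admits no $\mb E_3$-ring structure.
\end{prop}

\begin{proof}
Given such a structure, truncation and reduction mod $p$ would give an $\mb E_3$-map $T(n)\to H\Fp$. Its image in homology is $\Fp[z_1,\dots,z_n]$.

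On classes of degree $2p^n-2$, the homology of an $\mb E_3$-ring has a natural top Dyer--Lashof operation. For $\mb E_\infty$-rings it agrees with $Q^{p^n}$ if $p$ is odd, and with $Q^{2^{n+1}}$ if $p=2$. Steinberger proved that $Q^{p^n}\zeta_n=\zeta_{n+1}$ in $\mathcal A_*$ at every prime \cite[III.2.2, III.2.3]{bmms}. Using the Cartan formula when $p=2$, we find that the top operation takes $z_n$ to $z_{n+1}$. This class is not in the image, which is a contradiction.
\end{proof}

\end{document}
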